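\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Orthogonal polynomials under a one-point Dini condition]
{Asymptotic behavior of orthogonal polynomials under a one-point Dini condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42C05, 47B36, 34B20, 39A70}
\keywords{Orthogonal polynomials, Jacobi matrices, Bernstein--Szeg\H{o} asymptotics, Steklov problem, Dini condition, Weyl functions}

\begin{abstract}
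We obtain the asymptotics of orthonormal polynomials $P_n(\lambda)$ at a real point $\lambda$ from the behavior of the orthogonality measure at this point. If the measure has a positive density at $\lambda$ and satisfies Dini's condition there, then the sequence $P_n(\lambda)$ is bounded. Nothing is required elsewhere: the Szeg\H{o} condition may fail and the support is arbitrary. If the logarithm of the density also satisfies Dini's condition and the moment problem is determinate, then $P_n(\lambda)$ obeys a formula of Bernstein--Szeg\H{o} type. Its amplitude and phase are given by the same semiclassical expressions for all measures. The formula is locally uniform on intervals where the measure is given by a positive Dini continuous weight. No weaker modulus of continuity at the point implies boundedness. The proofs rest on one scale-invariant inequality for the Weyl functions of all tails of a Jacobi matrix.
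\end{abstract}

\maketitle

\section{Introduction}

\subsection{Jacobi matrices and orthogonal polynomials}

Let $\rho$ be a probability measure on $\R$ with infinite support and finite moments. We write $d\rho=w\,dx+d\rho_s$, where $\rho_s$ is singular. The orthonormal polynomials $P_n$ of $\rho$, with positive leading coefficients, solve the equation
\begin{equation}\label{eq:rec}
a_{n-1}y_{n-1}+b_ny_n+a_ny_{n+1}=zy_n,\quad n\ge0,
\end{equation}
with $P_{-1}=0$, $P_0=1$. Here $a_n>0$ and $b_n\in\R$, $n\ge 0$, are the entries of the Jacobi matrix $J$, and we put $a_{-1}=1$. The zeros of $P_n$ are the eigenvalues of the upper left $n\times n$ block $J^{(n)}$ of $J$. We also need the functions
\[
G_n(z)=\int_\R\frac{P_n(x)^2\,d\rho(x)}{x-z},\quad \Im z>0 .
\]
If the moment problem for $\rho$ is determinate, in particular if the support is compact, they are the diagonal entries of the resolvent of $J$. The matrix with $a_n=1/2$, $b_n=0$ is denoted by $J_0$.

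\subsection{Statement of the problem}

The behavior of $P_n(\lambda)$ inside the spectrum can be studied either from the coefficients or from the measure. Suppose first that
\begin{equation}\label{eq:nevai}
a_n\to1/2,\quad b_n\to0,
\end{equation}
and that both sequences have bounded variation. Then $w$ is continuous and positive on $(-1,1)$, and
\begin{equation}\label{eq:BS}
P_n(\lambda)=(2/\pi)^{1/2}w(\lambda)^{-1/2}(1-\lambda^2)^{-1/4}\sin\varphi_n(\lambda)+o(1).
\end{equation}
This is due to M\'at\'e, Nevai and Totik \cite{MNT1}. Yafaev \cite{Yaf} derived it by the Liouville--Green method. Up to a convergent term, $\varphi_n$ is the sum of the local quasi-momenta $\arccos\big((\lambda-b_k)/2a_k\big)$ over $k<n$.

The approach from the measure goes back to Bernstein \cite{Ber}; see \cite[Theorem~12.1.4]{Sz}. It gives \eqref{eq:BS} with $\varphi_n=n\arccos\lambda+{\rm const}$ for regular weights on $[-1,1]$. Its later versions need regularity only near $\lambda$, but they keep a global hypothesis, usually the Szeg\H{o} condition $\int_{-1}^1(1-x^2)^{-1/2}\log w\,dx>-\infty$. This condition excludes already the Pollaczek polynomials, the basic example with long-range coefficients.

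The amplitude in \eqref{eq:BS} involves the weight at the point $\lambda$ only. We therefore ask whether a global hypothesis is needed at all. For Fourier series the answer is given by Riemann's localization principle and Dini's test. The map $\rho\mapsto P_n$, however, is nonlinear. A change of $\rho$ far from $\lambda$ can shift the phase by an amount of order $n$, and for a general measure there is no model with which to compare $P_n$. Some quantitative condition at $\lambda$ is necessary: Steklov's conjecture, that $P_n(\lambda)$ is bounded for weights separated from zero, is false \cite{Rak1}, even for continuous weights \cite{Amb}.

\subsection{Main results}

We call $\lambda$ a \emph{Dini point} of $\rho$ if, for some number $w(\lambda)>0$ and some $\epsilon>0$,
\begin{equation}\label{eq:D}
\int_{|x-\lambda|<\epsilon}\frac{|w(x)-w(\lambda)|\,dx+d\rho_s(x)}{|x-\lambda|}<\infty .
\end{equation}
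Gaps of the support and singular components of $\rho$ may accumulate at such a point. We call an open interval a \emph{Dini interval} if $\rho_s$ vanishes on it and $w$ is positive there, with a modulus of continuity $\omega$ on each compact subset satisfying $\int_0^1\omega(t)t^{-1}dt<\infty$.

Our first result (Theorem~\ref{th:bound}) is that, for every measure,
\[
\sup_n|P_n(\lambda)|<\infty\quad\text{at every Dini point.}
\]
Under \eqref{eq:nevai}, formula \eqref{eq:BS} holds at every Dini point $\lambda\in(-1,1)$, with $\varphi_{n+1}-\varphi_n\to\arccos\lambda$ (Corollary~\ref{cor:nevai}). Condition \eqref{eq:D} cannot be replaced by $|w(x)-w(\lambda)|=O(\omega(|x-\lambda|))$ for any concave modulus $\omega$ with divergent Dini integral (Theorem~\ref{th:sharp}).

The second result determines the amplitude and the phase for all determinate measures. Assume in addition that
\begin{equation}\label{eq:logD}
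\int_{|x|<\epsilon}\Big|\log\frac{w(\lambda+x)}{w(\lambda)}\Big|\frac{dx}{|x|}<\infty .
\end{equation}
If $w$ is separated from zero near $\lambda$, this follows from \eqref{eq:D} for small $\epsilon$. Fix an even function $\chi\in C_0^\infty(-\epsilon,\epsilon)$ which equals $1$ near $0$ and is nonincreasing on $(0,\epsilon)$. For a function $F$ on the upper half-plane $\C_+$, put
\begin{equation}\label{eq:av}
\la F\ra=\frac1\pi\int_0^\infty|\chi'(r)|\int_0^\pi F(\lambda+re^{it})\,dt\,dr .
\end{equation}
This is a mean of $F$ over a fixed half-annulus around $\lambda$. Define
\begin{equation}\label{eq:AP}
\begin{gathered}
A_n=\exp\big(\tfrac12\la\log|G_n|\ra\big),\qquad
\Phi_n=\la\arg P_n\ra-\tfrac12\la\arg(-iG_n)\ra,\\
\eta=\frac1{2\pi}\int\chi(x)\log\frac{w(\lambda+x)}{w(\lambda)}\,\frac{dx}x .
\end{gathered}
\end{equation}
Here $|\arg(-iG_n)|<\pi/2$, and $\arg P_n(z)$ is the sum of $\arg(z-x_j)\in(0,\pi)$ over the zeros $x_j$. We prove in Theorem~\ref{th:main} that
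\begin{equation}\label{eq:main}
P_n(\lambda)=\Big(\frac2{\pi w(\lambda)}\Big)^{1/2}A_n\big(\cos(\Phi_n+\eta)+o(1)\big).
\end{equation}
All these results are locally uniform on Dini intervals.

Formula \eqref{eq:main} is semiclassical. We have $\la\arg P_n\ra=\Tr\psi(J^{(n)})$, where $\psi$ is a $C^\infty$ function independent of $n$ and $\rho$. For a bounded Jacobi matrix, the $k$-th diagonal entry of a smooth function of it depends mainly on the coefficients with indices near $k$. For constant coefficients $a,b$ and small $\epsilon$, this entry tends to $\arccos((\lambda-b)/2a)$ away from the ends; see \eqref{eq:const}. Thus the trace takes the place of the Liouville--Green phase, although the coefficients need not vary slowly or converge. The term $\eta$ is a local version of the argument of the Szeg\H{o} function.

For example, \eqref{eq:main} applies to any positive Dini continuous weight on the open interval $(-1,1)$, however fast or irregularly it vanishes at the ends. It applies equally to several intervals and to determinate weights on the whole line. For Hilbert--Schmidt perturbations of $J_0$, it gives the explicit phase of \cite{Yaf} without the assumption of bounded variation (Corollary~\ref{cor:HS}).

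\subsection{Scheme of the approach}

We use four steps.

a. The amplitude of $P_n(\lambda)$ is determined by the value at $\lambda+i0$ of the Weyl function $M_n$ of the $n$-th tail of $J$. In Section~2 we prove that
\[
\frac{\Im z\,|M_n'(z)|}{\Im M_n(z)}\le16\beta(z)\quad\text{for all }n\ge0,\ z\in\C_+ ,
\]
where $\beta(z)$ is the relative mean oscillation of $\rho$ seen from $z$. It is essential that the right-hand side is linear in the oscillation and does not contain $n$.

b. At a Dini point, $\beta(\lambda+iy)/y$ is integrable at $y=0$. Hence $M_n(\lambda+iy)$ converges as $y\to0$ uniformly in $n$. This gives boundedness (Section~3).

c. The phase is a singular integral of $\log\Im M_n$. In Section~4 we split it into scales. Each fixed scale is evaluated by weak convergence, and the small scales are summed by the estimates of Section~2.

d. In Section~5 we construct counterexamples from symmetric blocks of coefficients. A block is almost transparent near $\lambda$, while solutions are large in its middle.

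By $C$ we denote constants that do not depend on $n$.

\subsection{Related research}

Local versions of Bernstein's theorem are due to Geronimus \cite{Ger}, Freud \cite{Fre} and Badkov \cite{Bad}. Badkov's theorem assumes Dini continuity on a subinterval together with the global Szeg\H{o} condition. Pointwise asymptotics in other settings were obtained under global assumptions of other kinds; see \cite{Wid} for several intervals and \cite{Dei,LL} for exponential weights. If $w>0$ almost everywhere on the support $[-1,1]$, a version of \eqref{eq:BS} holds in the mean \cite{MNT2}. Our hypotheses do not contain those of \cite{MNT1,Yaf}: bounded variation of the coefficients is a sufficient condition of a different type.

Purely local conditions are known to govern the Christoffel--Darboux kernel. The most general result, due to Eichinger, Luki\'c and Simanek \cite{ELS}, requires only a nonreal boundary value of the Weyl function at one point. Lubinsky \cite{Lub} used such universality to find limits of the ratios $P_n(\lambda+z/n)/P_n(\lambda)$. These results do not bound individual polynomials. As far as we know, boundedness and strong asymptotics without a global hypothesis have not been established before, even for weights analytic near $\lambda$. Almost everywhere convergence in the Szeg\H{o} class is a different problem; see \cite{Pol,Den,BN}.

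The closest predecessor of the inequality in step a is due to Bessonov and Denisov \cite{BD}. For Szeg\H{o} measures on the circle, they bound the oscillation of all Schur iterates in terms of a logarithmic entropy. Our estimate is linear in an $L^1$ oscillation and holds for every measure. The use of transfer matrices as hyperbolic isometries and the weak convergence argument of Section~4 follow ideas of Breimesser and Pearson \cite{BP}, Khrushchev \cite{Khr} and Remling \cite{Rem}. Control of a Green function through its argument is familiar from Craig \cite{Cra}. The insertion of successive blocks in Section~5 is modeled on Pearson \cite{Pea}.

\section{Weyl functions of the tails}

\subsection{Preliminaries}

A Herglotz function is an analytic map $\C_+\to\C_+$. Its values on $\R$ are understood as limits from above. Let $\dist$ be the distance in $\C_+$ for the metric $|dz|/\Im z$. Both $|\log p-\log q|$ and $|\log\Im p-\log\Im q|$ are at most $\dist(p,q)$. By the Schwarz--Pick lemma, a Herglotz function $F$ satisfies
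\begin{equation}\label{eq:SP}
|\log F(z)-\log F(z')|\le\dist(z,z').
\end{equation}

Let $Q_n$ be the solution of \eqref{eq:rec} with $Q_{-1}=-1$, $Q_0=0$. Put
\[
m(z)=\int\frac{d\rho(x)}{x-z},\qquad f_n(z)=Q_n(z)+m(z)P_n(z).
\]
We use the following classical facts \cite{Akh}. For $n\ge0$, we have $f_n(z)=\int P_n(x)(x-z)^{-1}d\rho(x)$ and $G_n=P_nf_n$. For $n\ge1$, the function $m^{(n)}=-Q_n/P_n$ is the Cauchy transform of a probability measure. If the moment problem is determinate, then $m^{(n)}\to m$ locally uniformly in $\C_+$.

Given $\mu\in\C_+$, we introduce a second solution and two ratios:
\[
u_n=Q_n+\bar\mu P_n,\qquad M_n=-a_n\frac{f_{n+1}}{f_n},\qquad N_n=a_n\frac{u_{n+1}}{u_n}.
\]
Note that $M_n$ does not depend on $\mu$. For bounded $J$, the function $a_n^{-2}M_n$ is the Weyl function of $J$ with the first $n+1$ rows and columns removed.

\begin{lemma}\label{lem:green}
The functions $M_n$ and $N_n$, $n\ge0$, are Herglotz functions, and $\Im N_n(z)\ge\Im z$. Suppose that $m(x+i0)$ exists and has imaginary part $\pi w(x)>0$. Then, at the point $x$, we have $f_n\ne0$ and
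\begin{equation}\label{eq:amp}
\Im M_n=\frac{\pi w}{|f_n|^2},\qquad P_n=\frac{\sin\arg f_n}{\sqrt{\pi w\,\Im M_n}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $y_n=Q_n+cP_n$. Multiply \eqref{eq:rec} by $\bar y_n$, take imaginary parts and sum. This gives
\begin{equation}\label{eq:green}
\Im(a_ny_{n+1}\bar y_n)=-\Im c+\Im z\sum_{k=0}^n|y_k|^2 .
\end{equation}
The choice $c=\bar\mu$ proves the statements about $N_n$. By Bessel's inequality, $\Im m\ge\Im z\sum_{k\ge0}|f_k|^2$. Two consecutive $f_k$ cannot both vanish, so for $c=m(z)$ the right-hand side of \eqref{eq:green} is negative. Hence $\Im M_n>0$. For real $z=x$, identity \eqref{eq:green} gives the first formula in \eqref{eq:amp}. The second follows from $\Im f_n=\pi wP_n$.
\end{proof}

\subsection{Mean oscillation}

Fix $z_0\in\C_+$ and put
\[
d\nu(x)=\frac{\Im z_0}{\pi}\frac{dx}{|x-z_0|^2},\qquad
\xi(z)=\frac{z-z_0}{z-\bar z_0},\qquad w_{z_0}=\frac{\Im m(z_0)}\pi .
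\]
The map $\xi$ takes $\C_+$ to the unit disc and $\nu$ to normalized arc length. We write $\hat F(k)=\int F\bar\xi^{\,k}d\nu$. For $F$ in the Hardy space $H^2$, these are the Taylor coefficients in the variable $\xi$. Define
\[
\beta=\beta(z_0)=\int\big(1-w/w_{z_0}\big)_+\,d\nu .
\]
Since $\int w\,d\nu\le w_{z_0}$, we have $\int|1-w/w_{z_0}|\,d\nu\le2\beta$.

In the rest of this section, $\mu=m(z_0)$ and
\begin{equation}\label{eq:s}
s=\frac{m-\mu}{m-\bar\mu}.
\end{equation}
Thus $|s|<1$ in $\C_+$ and $s(z_0)=0$. Almost everywhere on $\R$,
\begin{equation}\label{eq:sw}
1-|s|^2=|1-s|^2\,w/w_{z_0}.
\end{equation}

\begin{lemma}\label{lem:s}
We have $\int|s|^2d\nu\le2\beta$. If $H$ is analytic in $\C_+$ and $|H|\le1$, then
\begin{equation}\label{eq:weak}
\Big|\int s\bar H\bar\xi^{\,k}d\nu\Big|\le
\begin{cases}12\beta,&k\ge0,\\ 12(1+|k|)\beta,&k<0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
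Identity \eqref{eq:sw} is equivalent to
\[
s+\bar s-2|s|^2=|1-s|^2(w/w_{z_0}-1).
\]
Integrate it and use $\int s\,d\nu=0$ and $|1-s|^2\le4$. We get $\int|s|^2d\nu\le2\beta$. The same identity then gives $\int|s+\bar s|\,d\nu\le12\beta$.

Now write $s=(s+\bar s)-\bar s$ in \eqref{eq:weak}. The first term contributes at most $12\beta$. The second contributes $|\widehat{sH}(-k)|$, which is zero for $k\ge0$. In particular, taking $H=1$, we see that $|\hat s(j)|\le12\beta$ for all $j\ge 0$. For $k<0$, therefore,
\[
|\widehat{sH}(|k|)|\le\sum_{j=1}^{|k|}|\hat s(j)|\le12|k|\beta. \qedhere
\]
\end{proof}

\subsection{Main inequality}

On the real axis, $M_n$ is obtained from $m$ by a M\"obius map whose coefficients oscillate more and more as $n$ grows. We expand this map at the point $\mu$. The first two coefficients of the expansion turn out to be anti-analytic in the spectral variable, and the remainder is bounded uniformly in $n$.

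\begin{theorem}\label{th:key}
For every measure $\rho$, every $z_0\in\C_+$ and every $n\ge0$,
\begin{equation}\label{eq:key}
\frac{\Im z_0\,|M_n'(z_0)|}{\Im M_n(z_0)}\le16\beta(z_0).
\end{equation}
Moreover, if $N_n$ is constructed with $\mu=m(z_0)$, then the number
\[
r_n=\frac{N_n(z_0)+\ov{M_n(z_0)}}{N_n(z_0)+M_n(z_0)}
\]
satisfies $|r_n|\le16\beta(z_0)$.
\end{theorem}

\begin{proof}
Put $\mu_n=M_n(z_0)$ and consider the polynomials
\[
A=a_nu_{n+1}+\mu_nu_n,\qquad B=a_nu_{n+1}+\bar\mu_nu_n .
\]
By \eqref{eq:green}, for $\Im z\ge0$,
\[
|A|^2-|B|^2=4\Im\mu_n\,\Im(a_nu_{n+1}\bar u_n)\ge\kappa:=4\Im\mu_n\Im\mu,
\]
with equality on $\R$. Hence $r=B/A$ and $\tau=\kappa/A^2$ are analytic in $\C_+$ and bounded by $1$. On $\R$ we have $|\tau|=1-|r|^2$. Also $r(z_0)=r_n$.

For real $x$, the sequence $f_k$ is proportional to $\bar u_k-su_k$. Therefore
\[
s_n:=\frac{M_n-\mu_n}{M_n-\bar\mu_n}
=\frac{\bar B-sA}{\bar A-sB}
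=\bar r-\frac{\bar\tau s}{1-sB/\bar A}
\]
almost everywhere on $\R$. Since $|B/\bar A|=|r|$, it follows that
\begin{equation}\label{eq:exp}
|s_n-\bar r+\bar\tau s|\le\frac{(1-|r|^2)\,|r|\,|s|^2}{1-|r|}\le2|s|^2 .
\end{equation}
The function $s_n$ is bounded and analytic, and $s_n(z_0)=0$. The modulus of $\hat s_n(1)$ is the left-hand side of \eqref{eq:key}.

Integrate the expression $s_n-\bar r+\bar\tau s$ against $\bar\xi\,d\nu$. The term $\bar r$ gives zero. By Lemma~\ref{lem:s}, the term $\bar\tau s$ gives at most $12\beta$, and the right-hand side of \eqref{eq:exp} gives at most $4\beta$. This proves \eqref{eq:key}. Integrating against $d\nu$ instead, we obtain $|r(z_0)|\le16\beta$.
\end{proof}

\section{Dini points}

\subsection{Uniform estimates}

Put
\[
D(y)=\int_0^y\beta(\lambda+it)\,\frac{dt}t .
\]

\begin{lemma}\label{lem:D}
If $\lambda$ is a Dini point, then $D(y)<\infty$ for all $y>0$, and
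\[
w_{\lambda+iy}\to w(\lambda),\qquad\beta(\lambda+iy)\to0,\qquad D(y)\to0\qquad\text{as }y\to0 .
\]
The convergence is locally uniform on Dini intervals.
\end{lemma}

\begin{proof}
Let $d\sigma=|w-w(\lambda)|\,dx+d\rho_s$, and let $p(y)$ be the Poisson integral of $\sigma$ at $\lambda+iy$. Then $|w_{\lambda+iy}-w(\lambda)|\le p(y)$ and $\beta(\lambda+iy)\le2p(y)/w_{\lambda+iy}$. Furthermore,
\[
p(y)+\int_0^yp(t)\frac{dt}t\le C\int\min\Big\{\frac1{|x-\lambda|},\frac y{|x-\lambda|^2}\Big\}d\sigma(x).
\]
The right-hand side is finite and tends to zero by \eqref{eq:D}. On compact subsets of a Dini interval it does so uniformly.
\end{proof}

\begin{theorem}\label{th:bound}
Let $\rho$ be an arbitrary probability measure with infinite support and finite moments, and let $\lambda$ be a Dini point. Then $m(\lambda+i0)$ exists and has imaginary part $\pi w(\lambda)$. For all $n\ge0$ and $y>0$,
\begin{equation}\label{eq:unif}
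\dist\big(M_n(\lambda+iy),M_n(\lambda+i0)\big)\le16D(y).
\end{equation}
If $y$ is chosen so that $\beta(\lambda+iy)\le1/48$, then
\begin{equation}\label{eq:bound}
w(\lambda)P_n(\lambda)^2\le\frac2{\pi y}\,e^{16D(y)},\qquad n\ge0 .
\end{equation}
In particular, the polynomials are bounded at $\lambda$, and they are uniformly bounded on compact subsets of Dini intervals.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:s}, $\Im z_0\,|m'(z_0)|/\Im m(z_0)=|\hat s(1)|\le12\beta(z_0)$. So the curve $m(\lambda+it)$, $0<t<y$, has finite hyperbolic length and converges to a point of $\C_+$. Its imaginary part is identified by Lemma~\ref{lem:D}. In the same way, integration of \eqref{eq:key} gives \eqref{eq:unif}.

Take $z_0=\lambda+iy$ with $\beta(z_0)\le1/48$. By Theorem~\ref{th:key}, at the point $z_0$,
\[
\frac{|\Im N_n-\Im M_n|}{\Im N_n+\Im M_n}\le|r_n|\le\frac13 .
\]
Hence $\Im M_n(z_0)\ge\frac12\Im N_n(z_0)\ge y/2$. By \eqref{eq:unif}, we get $\Im M_n(\lambda+i0)\ge\frac y2e^{-16D(y)}$. It remains to use \eqref{eq:amp}.
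\end{proof}

\subsection{Compact perturbations}

Estimate \eqref{eq:unif} allows us to interchange the limits $n\to\infty$ and $y\to0$. Thus asymptotics of $M_n$ off the real axis carry over to Dini points. Here is the basic case.

\begin{corollary}\label{cor:nevai}
Assume \eqref{eq:nevai}, and let $\lambda=\cos\theta$, $0<\theta<\pi$, be a Dini point. Then \eqref{eq:BS} holds with $\varphi_{n+1}-\varphi_n\to\theta$. In particular,
\[
\lim_{n\to\infty}\big(P_n(\lambda)^2-P_{n-1}(\lambda)P_{n+1}(\lambda)\big)=\frac{2\sqrt{1-\lambda^2}}{\pi w(\lambda)} .
\]
These relations are locally uniform on Dini intervals contained in $(-1,1)$.
\end{corollary}

\begin{proof}
The tails of $J$ converge to $J_0$ in norm. Hence $M_n(z)\to-\frac12(z-\sqrt{z^2-1})$ locally uniformly in $\C_+$, where $\sqrt{z^2-1}\sim z$ at infinity. By \eqref{eq:unif}, $M_n(\lambda+i0)\to-\frac12e^{-i\theta}$. So $\Im M_n\to\frac12\sin\theta$ and $f_{n+1}/f_n\to e^{-i\theta}$ at the point $\lambda$. Apply \eqref{eq:amp} with $\varphi_n=\pi-\arg f_n$.
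\end{proof}

By Rakhmanov's theorem \cite{Rak2}, condition \eqref{eq:nevai} holds whenever $\rho$ is supported by $[-1,1]$ and $w>0$ almost everywhere there.

\subsection{Differential operators}

The same argument applies to Schr\"odinger operators. Absolutely continuous spectrum by itself does not force generalized eigenfunctions to be bounded, even almost everywhere; see \cite{Avi} for the discrete case.

\begin{theorem}\label{th:schr}
Let $q$ be real and bounded, and let $\rho$ be the spectral measure of $-d^2/dt^2+q$ on $(0,\infty)$ with the Dirichlet condition. If $\lambda$ satisfies \eqref{eq:D}, then all solutions of $-y''+qy=\lambda y$ are bounded.
\end{theorem}

\begin{proof}
Replace $Q_n$ and $P_n$ by the solutions with Cauchy data $(1,0)$ and $(0,1)$. Replace the pair $(y_n,a_ny_{n+1})$ by $(y(t),-y'(t))$. Identity \eqref{eq:green} remains true with an integral in place of the sum, and $\Im m$ is still $\pi$ times the Poisson integral of $\rho$. So the proofs of \eqref{eq:key} and \eqref{eq:unif} apply to $M_t=f'(t)/f(t)$.

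This is the Weyl function of the potential $q(t+\cdot)$. Since $q$ is bounded, the values $M_t(\lambda+i)$ lie in a compact subset of $\C_+$. By \eqref{eq:unif}, so do the values $M_t(\lambda+i0)$. Hence $|f(t)|^2=\pi w(\lambda)/\Im M_t(\lambda+i0)$ is bounded. The solutions $f$ and $\bar f$ are linearly independent.
\end{proof}

\section{Asymptotic formula}

In this section the moment problem is determinate, and \eqref{eq:D} and \eqref{eq:logD} hold.

\subsection{Means over half-annuli}

For $0<\delta\le1$, put $\chi_\delta(x)=\chi(x/\delta)$. Let $\la F\ra_\delta$ be the mean \eqref{eq:av} with $\chi_\delta$ in place of $\chi$. Suppose that $F$ is a linear combination of logarithms of Herglotz functions. It attains its boundary values in $L^1_{\rm loc}$. Apply Cauchy's theorem to $F(z)/(z-\lambda)$ in the half-annulus with radii $\delta'r<\delta r$, and average over $r$. We obtain
\begin{equation}\label{eq:cauchy}
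\la F\ra_{\delta'}-\la F\ra_\delta=\frac1{\pi i}\int\frac{\chi_\delta(x)-\chi_{\delta'}(x)}x\,F(\lambda+x)\,dx .
\end{equation}
If $F$ has a finite nontangential limit at $\lambda$, then $\la F\ra_{\delta'}\to F(\lambda+i0)$ as $\delta'\to0$. Indeed, \eqref{eq:SP} provides an integrable majorant for $F(\lambda+\delta're^{it})-F(\lambda+i\delta')$. Consequently,
\begin{equation}\label{eq:pv}
\Im F(\lambda+i0)=\la\Im F\ra-\frac1\pi\,{\rm p.v.}\!\int\chi(x)\Re F(\lambda+x)\,\frac{dx}x .
\end{equation}
Here and below, principal values are taken with the cutoffs $1-\chi_{\delta'}$.

We shall apply \eqref{eq:pv} to $\log f_n$. By \eqref{eq:amp},
\begin{equation}\label{eq:v}
2\log|f_n|=\log(\pi w)+v_n,\quad\text{where}\quad v_n=-\log\Im M_n .
\end{equation}
Thus we have to find $v_n(\lambda)$ and the singular integral of $v_n$.

\subsection{An auxiliary Green function}

Let $\mu\in\C_+$ be arbitrary, define $s$ by \eqref{eq:s}, and let $n\ge1$. Put
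\[
\Theta_n=\frac{m^{(n)}-\mu}{m^{(n)}-\bar\mu}=\frac{Q_n+\mu P_n}{Q_n+\bar\mu P_n},\qquad
\mathcal G_n=-\frac1{M_n+N_n},\qquad \Lambda_n=\log(-2i\,\mathcal G_n).
\]
The function $\Theta_n$ is inner, $\mathcal G_n$ is a Herglotz function, and $|\Im\Lambda_n|<\pi/2$.

\begin{lemma}\label{lem:id}
Almost everywhere on $\R$,
\begin{equation}\label{eq:arg}
\Im\Lambda_n=\arg(1-s\bar\Theta_n).
\end{equation}
Almost everywhere on the set where $w>0$,
\begin{equation}\label{eq:id}
v_n=\Lambda_n+\ov{L_n},\qquad L_n=\log(1-s\bar\Theta_n)-\log(1-|s|^2).
\end{equation}
\end{lemma}

\begin{proof}
The Wronskian $a_n(f_nu_{n+1}-f_{n+1}u_n)$ does not depend on $n$ and equals $m-\bar\mu$. A direct calculation therefore gives
\begin{equation}\label{eq:GG}
\mathcal G_n=\frac{f_nu_n}{\bar\mu-m},\qquad f_n=\frac{m-\bar\mu}{2i\Im\mu}\,u_n(\Theta_n-s).
\end{equation}
On $\R$ we have $u_n^2\Theta_n=|u_n|^2$. Hence
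\[
-2i\,\mathcal G_n=\frac{|u_n|^2}{\Im\mu}(1-s\bar\Theta_n),
\]
which proves \eqref{eq:arg}. Since $4\pi w\Im\mu=|m-\bar\mu|^2(1-|s|^2)$, we also get
\[
e^{v_n}=\frac{|f_n|^2}{\pi w}=\frac{|u_n|^2}{\Im\mu}\,\frac{|1-s\bar\Theta_n|^2}{1-|s|^2}.
\]
The last two formulas give \eqref{eq:id}.
\end{proof}

\subsection{Fixed scales}

Put $\Gamma_n=\log(-2iG_n)$.

\begin{lemma}\label{lem:fixed}
Fix $\delta\in(0,1]$. For every $\mu\in\C_+$, we have $\la\Lambda_n-\Gamma_n\ra_\delta\to0$ as $n\to\infty$. Moreover,
\begin{equation}\label{eq:fixed}
\la\Gamma_n\ra=\la\Gamma_n\ra_\delta+\frac i\pi\int\frac{\chi(x)-\chi_\delta(x)}x\,v_n(\lambda+x)\,dx+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:GG}, $\Lambda_n-\Gamma_n=\log(m^{(n)}-\bar\mu)-\log(m-\bar\mu)$. This tends to zero locally uniformly in $\C_+$. Both $|m^{(n)}-\bar\mu|$ and $|m-\bar\mu|$ lie between $\Im\mu$ and $|\mu|+1/\Im z$. Dominated convergence proves the first statement.

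Now take $\mu=i$. The functions $\Theta_n^k$ are bounded by $1$ and converge to $s^k$ in $\C_+$. So their boundary values converge weak-$*$ in $L^\infty(\R)$. The function
\[
-\log(1-|s|^2)=2\log|m+i|-\log(4\pi w)
\]
is integrable on $I=(\lambda-\epsilon,\lambda+\epsilon)$ by \eqref{eq:logD}. Therefore the series
\[
\log(1-s\bar\Theta_n)=-\sum_{k\ge1}k^{-1}s^k\bar\Theta_n^{\,k}
\]
has the majorant $\sum k^{-1}|s|^k\in L^1(I)$. Passing to the limit term by term, we see that its sum tends to $\log(1-|s|^2)$ weakly in $L^1(I)$. Thus $L_n\to0$ weakly in $L^1(I)$. To get \eqref{eq:fixed}, apply \eqref{eq:cauchy} to $\Lambda_n$ and use \eqref{eq:id} and the first statement.
\end{proof}

\subsection{Small scales}

The function $v_n$ does not depend on $\mu$. We may therefore choose $\mu$ anew at each scale.

\begin{lemma}\label{lem:small}
Let $z_0=\lambda+iy$, $y\le1$, and $\mu=m(z_0)$. Assume that $\beta=\beta(z_0)\le1/48$ and $w_{z_0}\le2w(\lambda)$. Then, for all $n\ge1$,
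\begin{equation}\label{eq:small1}
\big|\la\Lambda_n\ra_y+\log\Im M_n(z_0)\big|\le\varkappa(\beta),
\end{equation}
where $\varkappa(\beta)\to0$ as $\beta\to0$, and
\begin{equation}\label{eq:small2}
\Big|\frac1y\int\chi'(x/y)\,v_n(\lambda+x)\,dx\Big|\le C\beta+\frac Cy\int_{|x|<\epsilon y}\Big|\log\frac{w(\lambda+x)}{w(\lambda)}\Big|dx .
\end{equation}
The function $\varkappa$ and the constant $C$ depend only on $\chi$.
\end{lemma}

\begin{proof}
By \eqref{eq:arg}, $|\Im\Lambda_n+\Im(s\bar\Theta_n)|\le C|s|^2$ on $\R$. Since $\Lambda_n\in H^2$, its $k$-th Taylor coefficient, $k\ge1$, is $2i$ times the $k$-th Fourier coefficient of $\Im\Lambda_n$. Lemma~\ref{lem:s} with $H=\Theta_n$ gives
\begin{equation}\label{eq:coef}
|\hat\Lambda_n(k)|\le Ck\beta,\qquad k\ge1 .
\end{equation}
Together with \eqref{eq:SP}, this yields
\[
|\Lambda_n(z)-\Lambda_n(z_0)|\le\min\big\{C\beta(1-|\xi(z)|)^{-2},\ \dist(z,z_0)\big\}.
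\]
For a given value of $\beta$, the mean $\la\cdot\ra_y$ of the right-hand side does not depend on $y$. It tends to zero with $\beta$ by dominated convergence. Further, the definition of $r_n$ shows that
\[
\Lambda_n(z_0)=-\log\Im M_n(z_0)+\log(1-r_n).
\]
Since $|r_n|\le16\beta$, we obtain \eqref{eq:small1}.

To prove \eqref{eq:small2}, write $y^{-1}\chi'((x-\lambda)/y)\,dx=\Psi\,d\nu$. As a function of $\xi$ on the unit circle, $\Psi$ is real, smooth and independent of $y$, and its mean is zero. By \eqref{eq:coef} and \eqref{eq:weak},
\[
\Big|\int\Psi\Lambda_n\,d\nu\Big|+\Big|\int\Psi s\bar\Theta_n\,d\nu\Big|\le C\beta .
\]
Put $\ell=-\log(1-|s|^2)$. Comparison of power series gives $|L_n+s\bar\Theta_n|\le2\ell$. In view of \eqref{eq:id}, it remains to estimate $\int|\Psi|\,\ell\,d\nu$.

The set where $|s|\le1/2$ contributes at most $C\int|s|^2d\nu\le C\beta$. Its complement $E$ has measure $\nu(E)\le8\beta$. By \eqref{eq:sw},
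\[
\ell=\log(w_{z_0}/w)+2\Re h,\qquad h=-\log(1-s).
\]
The function $h$ belongs to $H^2$, vanishes at $z_0$, and satisfies $|\Im h|\le\frac\pi2|s|$. Hence $\int(\Re h)^2d\nu=\int(\Im h)^2d\nu\le C\beta$. The Cauchy--Schwarz inequality gives $\int_E|\Re h|\,d\nu\le C\beta$. Finally, $\log(w_{z_0}/w)\le\log2+|\log(w/w(\lambda))|$. The constant $\log2$ contributes at most $C\nu(E)$, and the other term gives the integral in \eqref{eq:small2}.
\end{proof}

\subsection{Amplitude and phase}

We can now prove the general formula.

\begin{theorem}\label{th:main}
Let the moment problem for $\rho$ be determinate, and let $\lambda$ satisfy \eqref{eq:D} and \eqref{eq:logD}. Define $A_n$, $\Phi_n$ and $\eta$ by \eqref{eq:AP}. Then
\[
P_n(\lambda)=\Big(\frac2{\pi w(\lambda)}\Big)^{1/2}A_n\big(\cos(\Phi_n+\eta)+o(1)\big),\qquad n\to\infty .
\]
If $K$ is a compact subset of a Dini interval and $\epsilon$ is less than the distance from $K$ to its ends, then this relation is uniform in $\lambda\in K$.
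\end{theorem}

\begin{proof}
Note that
\[
\frac{\chi_\delta(x)-\chi_{\delta'}(x)}x=-\int_{\delta'}^\delta\chi'(x/y)\,\frac{dy}{y^2}.
\]
Integrate \eqref{eq:small2} against $dy/y$. We see that the principal value
\[
I_n(\delta)={\rm p.v.}\!\int\chi_\delta(x)\,v_n(\lambda+x)\,\frac{dx}x
\]
exists and that, for small $\delta$,
\[
\sup_n|I_n(\delta)|\le CD(\delta)+C\int_{|x|<\epsilon\delta}\Big|\log\frac{w(\lambda+x)}{w(\lambda)}\Big|\frac{dx}{|x|}.
\]
The right-hand side tends to zero with $\delta$. Next, combine \eqref{eq:small1} for $y=\delta$ with \eqref{eq:unif} and the first statement of Lemma~\ref{lem:fixed}. This gives
\[
\limsup_{n\to\infty}\big|\la\Gamma_n\ra_\delta-v_n(\lambda)\big|\le\varkappa(\beta(\lambda+i\delta))+16D(\delta),
\]
which also tends to zero with $\delta$. The integral in \eqref{eq:fixed} equals $I_n(1)-I_n(\delta)$. Letting first $n\to\infty$ and then $\delta\to0$, we obtain
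\begin{equation}\label{eq:both}
\la\Gamma_n\ra=v_n(\lambda)+\frac i\pi I_n(1)+o(1).
\end{equation}
The real part of \eqref{eq:both} says that
\[
1/\Im M_n(\lambda+i0)=2A_n^2\,(1+o(1)).
\]
By \eqref{eq:amp}, this is the required amplitude.

Now apply \eqref{eq:pv} to $\log f_n=\log G_n-\log P_n$. By Lindel\"of's theorem, the limit $m(\lambda+i0)$ is nontangential, and $f_n(\lambda+i0)\ne0$. Using \eqref{eq:v}, we find that
\[
\arg f_n(\lambda+i0)=\la\arg G_n\ra-\la\arg P_n\ra-\eta-\frac1{2\pi}I_n(1).
\]
The imaginary part of \eqref{eq:both} gives $\pi^{-1}I_n(1)=\la\arg(-iG_n)\ra+o(1)$. Hence
\begin{equation}\label{eq:phase}
\arg f_n(\lambda+i0)=\pi/2-\Phi_n-\eta+o(1).
\end{equation}
Substitution into \eqref{eq:amp} proves the formula.

It remains to check uniformity on $K$. The estimates for small $\delta$ are uniform by Lemma~\ref{lem:D} and Dini continuity. For fixed $\delta$, the points $\mu=m(\lambda+i\delta)$ form a compact subset of $\C_+$. The translates by $\lambda\in K$ of the test function $(\chi-\chi_\delta)(x)/x$ form a compact set in the uniform norm. So both limits in Lemma~\ref{lem:fixed} are uniform as well.
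\end{proof}

The phase also counts zeros, as in the Bohr--Sommerfeld rule.

\begin{corollary}
Under the assumptions of Theorem~\ref{th:main}, let $Z_n$ be the number of zeros of $P_n$ in $(\lambda,\infty)$. Then, for those $n$ for which $P_n(\lambda)\ne0$,
\[
\big|Z_n-\pi^{-1}(\Phi_n+\eta)\big|\le1/2+o(1).
\]
\end{corollary}

\begin{proof}
At $\lambda+i0$ we have $\pi Z_n=\arg P_n=\arg G_n-\arg f_n$ and $0\le\arg G_n\le\pi$. Apply \eqref{eq:phase}.
\end{proof}

\subsection{Hilbert--Schmidt perturbations}

We now make the phase more explicit. For real $x$, put $\psi(x)=\la\arg(\,\cdot-x)\ra$. Then
\[
\la\arg P_n\ra=\Tr\psi(J^{(n)}).
\]
The function $\psi$ is smooth. Near $x=\lambda$ this is clear from the definition. For $x\ne\lambda$ it follows from \eqref{eq:pv} with $F(z)=\log(z-x)$.

Suppose that $[\lambda-\epsilon,\lambda+\epsilon]\subset(b-2a,b+2a)$. On this interval the function $\pi^{-1}\int_0^\pi\log(z-b-2a\cos t)\,dt$ has the boundary values $\log a+i\arccos((x-b)/2a)$. Its real part is constant, so \eqref{eq:pv} gives
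\begin{equation}\label{eq:const}
\frac1\pi\int_0^\pi\psi(b+2a\cos t)\,dt=\arccos\frac{\lambda-b}{2a}.
\end{equation}

\begin{corollary}\label{cor:HS}
Assume \eqref{eq:nevai}. Let $\lambda=\cos\theta$, $0<\theta<\pi$, satisfy \eqref{eq:D} and \eqref{eq:logD} with $\epsilon<1-|\lambda|$. Then \eqref{eq:BS} holds with
\begin{equation}\label{eq:phi}
\varphi_n=\Tr\psi(J^{(n)})+\frac\pi2+\frac1{2\pi}\,{\rm p.v.}\!\int\chi(x-\lambda)\,\frac{\log\big(w(x)\sqrt{1-x^2}\big)}{x-\lambda}\,dx .
\end{equation}
If, moreover, $\alpha_n=a_n-1/2$ and $b_n$ are square summable, one can take
\[
\varphi_n=n\theta+\frac1{\sin\theta}\sum_{k=0}^{n-1}(2\alpha_k\cos\theta+b_k)+\gamma(\lambda)
\]
with some number $\gamma(\lambda)$.
\end{corollary}

\begin{proof}
Under \eqref{eq:nevai}, $-iG_n(z)\to(1-z^2)^{-1/2}$ in $\C_+$. By \eqref{eq:SP}, the means of the logarithms converge too. Evaluate the real and imaginary parts of the limit by \eqref{eq:cauchy}. Then Theorem~\ref{th:main} turns into \eqref{eq:BS} with the phase \eqref{eq:phi}.

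Let $V=J-J_0$ be a Hilbert--Schmidt operator. We have
\[
\Tr\psi(J^{(n)})=\Tr\psi(J_0^{(n)})+\Tr\big(\psi'(J_0^{(n)})V^{(n)}\big)+\int_0^1\Tr\big(T_n(t)V^{(n)}\big)\,dt,
\]
where $T_n(t)=\psi'(J_0^{(n)}+tV^{(n)})-\psi'(J_0^{(n)})$. Extend all these matrices by zero. Since $\psi'$ is Lipschitz on compact sets, the operators $T_n(t)$ are uniformly bounded in the Hilbert--Schmidt norm. They converge strongly, and hence weakly in the Hilbert--Schmidt class. As $V^{(n)}\to V$ in this class, the last term has a finite limit.

The eigenvalues of $J_0^{(n)}$ are $\cos(\pi j/(n+1))$, $1\le j\le n$. By the trapezoidal rule and \eqref{eq:const}, the first term equals $n\theta+{\rm const}+o(1)$.

For the second term, put $c_l=\pi^{-1}\int_0^\pi\psi'(\cos t)\cos(lt)\,dt$. These numbers decay faster than any power of $|l|$. The $(k,l)$ entry of $\psi'(J_0^{(n)})$, $0\le k,l<n$, equals
\[
\sum_{j\in\mathbb Z}\big(c_{k-l+2j(n+1)}-c_{k+l+2+2j(n+1)}\big).
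\]
Since $\alpha_k,b_k\to0$, the second term is $\sum_{k<n}(c_0b_k+2c_1\alpha_k)+{\rm const}+o(1)$. Differentiating \eqref{eq:const} at $a=1/2$, $b=0$, we get $c_0=1/\sin\theta$ and $c_1=\cot\theta$.
\end{proof}

\section{Sharpness of the Dini condition}

In this section $b_n=0$ for all $n$. We fix a nondecreasing concave function $\omega$ on $[0,1]$ such that $\omega(+0)=0$, $\omega(1)=1$ and $\int_0^1\omega(t)t^{-1}dt=\infty$. Note that $\omega(t)\ge t$.

\subsection{Almost transparent blocks}

A block will be specified by the Weyl function of its even part.

\begin{lemma}\label{lem:g}
Let $0<\varepsilon<1/2$ and $T>0$. There is an even polynomial $q$, positive on $[-1,1]$, with the following properties. The measure $(\pi q(x)\sqrt{1-x^2})^{-1}dx$ on $[-1,1]$ has mass $1$, and its Cauchy transform $g$ satisfies
\begin{equation}\label{eq:g}
|g(0+i0)|>T,\qquad\frac{|\Re g(x+i0)|}{\Im g(x+i0)}\le3\varepsilon\,\omega(|x|)\quad\text{for }|x|\le1/2 .
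\end{equation}
\end{lemma}

\begin{proof}
Take an odd function $p\in C_0^\infty(-1/2,1/2)$ with $0\le p(x)\le\varepsilon\omega(x)$ for $x>0$. Since the Dini integral diverges, $\int p(x)x^{-1}dx$ can be made as large as we wish. Put
\[
g_*(z)=-\frac1{\sqrt{z^2-1}}\exp\Big(\frac1\pi\int\frac{p(x)\,dx}{x-z}\Big).
\]
On $(-1,1)$ we have $\arg g_*=\pi/2+p$. Thus $g_*$ is the Cauchy transform of a probability measure $W(x)(\pi\sqrt{1-x^2})^{-1}dx$, where $W$ is even, smooth and positive on $[-1,1]$. For a suitable $p$, the function $g_*$ satisfies \eqref{eq:g} with $2\varepsilon$ in place of $3\varepsilon$.

Approximate $1/W$ in $C^3[-1,1]$ by even polynomials $q$, normalized to keep the mass. The corresponding functions $g(x+i0)$ tend to $g_*(x+i0)$ in $C^1[-1/2,1/2]$, and $\Re g(0+i0)=0$ by symmetry. Since $\omega(t)\ge t$, inequalities \eqref{eq:g} hold for a sufficiently good approximation.
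\end{proof}

The measure in Lemma~\ref{lem:g} is a Bernstein--Szeg\H{o} measure. So its recurrence coefficients $a_k^*\in(0,1]$ equal $1/2$ for $k\ge L$, with some $L\ge1$; see \cite[\S2.6]{Sz}. Put $\hat a_0=a_0^*/\sqrt2$ and $\hat a_k=a_k^*$ for $k\ge1$.

Let $J$ be a matrix with $a_k=1/2$ for all large $k$. Choose an even $N>L+1$ such that $a_k=1/2$ for $k\ge N-L-1$. Define $\tilde J$ by
\[
\tilde a_{N+k}=\tilde a_{N-1-k}=\hat a_k,\qquad0\le k<L,
\]
leaving the other coefficients unchanged. Objects related to $\tilde J$ carry a tilde. Both spectral measures are absolutely continuous on $(-1,1)$ with positive continuous weights.

\begin{lemma}\label{lem:block}
For $|x|\le1/2$,
\[
|\log\tilde w(x)-\log w(x)|\le6\varepsilon\,\omega(|x|),\qquad
\tilde P_N(0)^2=\frac{2|g(0+i0)|}{\pi w(0)} .
\]
\end{lemma}

\begin{proof}
By construction, $-1/g=z+2\tilde M_N$. Let $x=\cos\theta$. Consider the map that sends $c$ to $-\tilde a_Ny_{N+1}/y_N$, where $y_n=\tilde Q_n(x)+c\tilde P_n(x)$. It is a M\"obius map with real coefficients that preserves $\C_+$, by \eqref{eq:green}. So it is a hyperbolic isometry. It sends $\tilde m(x)$ to $\tilde M_N(x)$.

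Now let $c=m(x)$. Then $y_n=f_n$ for $n\le N-L$. In particular, $y_n$ is proportional to $e^{-in\theta}$ at the two indices $n=N-L-1$ and $n=N-L$. The sequence $\ov{\tilde f_{2N-n}}$ has the same property. By the symmetry of the block, it solves the same equation for $|n-N|\le L$. Hence the two sequences are proportional there, and the image of $m(x)$ is
\[
-\tilde a_{N-1}\ov{\tilde f_{N-1}}\big/\,\ov{\tilde f_N}=-x-\ov{\tilde M_N(x)} .
\]
This point has the same imaginary part as $\tilde M_N(x)$. Therefore
\[
\dist(m(x),\tilde m(x))\le\frac{|\Re(x+2\tilde M_N)|}{\Im\tilde M_N}=\frac{2|\Re g|}{\Im g}\le6\varepsilon\,\omega(|x|).
\]
This proves the first statement and shows that $\tilde w(0)=w(0)$.

Since $\tilde b_n=0$ and $N$ is even, we have $\Re\tilde m(0)=0$ and $\tilde Q_N(0)=0$. So $\tilde f_N(0)$ is purely imaginary. Also $\Im\tilde M_N(0)=1/(2|g(0+i0)|)$. The second statement now follows from \eqref{eq:amp}.
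\end{proof}

\subsection{Unbounded polynomials}

It remains to insert infinitely many blocks.

\begin{theorem}\label{th:sharp}
For every modulus $\omega$ as above, there is an even compactly supported probability measure with the following properties. It is absolutely continuous on $(-1/2,1/2)$ with a positive continuous weight $w$, and
\[
|w(x)-w(0)|\le C\omega(|x|),\qquad\text{but}\qquad\sup_n|P_n(0)|=\infty .
\]
\end{theorem}

\begin{proof}
Start with $J_0$, whose weight is $w_0(x)=2\pi^{-1}\sqrt{1-x^2}$. At step $j\ge1$, insert a block with $\varepsilon=2^{-j-1}$ and $T=j$, centered at some $N_j$ to the right of the preceding blocks. Later steps do not change $P_{N_j}$. By Lemma~\ref{lem:block}, the weight at $0$ remains equal to $2/\pi$, and $P_{N_j}(0)^2>j$.

The coefficients stabilize and do not exceed $1$. So the spectral measures converge weakly to the spectral measure of the limiting matrix. By Lemma~\ref{lem:block}, the logarithms of their weights converge uniformly on $[-1/2,1/2]$. The limit satisfies $|\log w-\log w_0|\le3\omega(|x|)$. Since $|w_0(x)-w_0(0)|\le|x|\le\omega(|x|)$, the theorem follows.
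\end{proof}

\end{document}
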